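\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\ve{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{On higher correlations for generic dilates of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every $\alpha$, the sequence $\alpha n^d \bmod 1$ has Poissonian $\ell$-point correlation as soon as $d\ge 5(\ell-1)$, and Poissonian triple correlation as soon as $d\ge 6$. The convergence also holds in mean square, for which $d\ge 2(\ell-1)$ is necessary.
\end{abstract}
\maketitle

\section{Introduction and statements}

Rudnick and Sarnak \cite{RS} showed that for every integer $d\ge2$ and almost every $\alpha$, the fractional parts of $\alpha n^d$ have Poissonian pair correlation. The same is expected for correlations of every order $\ell$ (see \cite{RS}, \cite{RSZ}). This is known for lacunary sequences \cite{RZ}, and for $n^\theta$ with a generic exponent $\theta>4\ell^2-4\ell-1$ \cite{TY}. For $\alpha n^d$, Lutsko, Rome and Technau \cite{LRT} recently obtained the $\ell$-point correlation under the condition $d>(2\ell)^{4\ell}$, which for the triple correlation reads $d>6^{12}$. Their proof, like that in \cite{RS}, goes through convergence in mean square with respect to $\alpha$. The only known obstruction to such convergence occurs for $d<2(\ell-1)$. We show that the degree required is in fact linear in $\ell$.

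For a real sequence $(\theta_n)$ and $f\in C_c^\infty(\R^{\ell-1})$, let
\begin{equation}\label{R}
R_\ell(f,N)=\frac1N\sum_{\substack{1\le n_1,\dots,n_\ell\le N\\ \text{distinct}}}\ \sum_{\nu\in\Z^{\ell-1}}
f\Big(\big(N(\theta_{n_i}-\theta_{n_\ell}+\nu_i)\big)_{1\le i<\ell}\Big).
\end{equation}
The $\ell$-point correlation is Poissonian if $R_\ell(f,N)\to\int f$ for all such $f$. Put
\[
d_0(2)=3,\quad d_0(3)=6,\quad d_0(4)=9,\quad d_0(5)=13,\qquad d_0(\ell)=5(\ell-1)\ \text{ for }\ell\ge6 .
\]

\begin{theorem}
Let $\ell\ge2$ and let $P\in\Z[x]$ have degree $d\ge d_0(\ell)$. Fix arbitrary real numbers $\beta_n$ and positive integers $q_1<q_2<\cdots$ with $q_n\le n^{1+o(1)}$, and let
\[
\theta_n=\alpha P(q_n)+\beta_n .
\]
There is $\delta=\delta(\ell)>0$ such that, for every $f\in C_c^\infty(\R^{\ell-1})$,
\begin{equation}\label{var}
\int_0^1\Big|R_\ell(f,N)-\int f\Big|^2d\alpha\ll N^{-\delta}.
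\end{equation}
Moreover, $(\theta_n)$ has Poissonian $\ell$-point correlation for all $\alpha$ outside a set of Hausdorff dimension less than $1$.
\end{theorem}

Besides $\alpha n^d$, this covers $\alpha p^d$ with $p$ running over the primes, and real polynomials with generic leading coefficient and arbitrary fixed lower coefficients. Since the badly approximable numbers have dimension $1$, the conclusion holds on a subset of them of dimension $1$. In \cite{LRT} this was obtained for $d>(8\ell)^{16\ell}$.

The linear growth of $d_0(\ell)$ cannot be improved in \eqref{var}, for a reason going back to \cite{RS} (see also \cite{TW}). Take $\theta_n=\alpha n^d$ and $f\ge0$ with $f(0)>0$. If $c$ is small and $0\le\alpha\le cN^{-d-1}$, then $R_\ell(f,N)\gg N^{\ell-1}$. The left side of \eqref{var} is therefore $\gg N^{2\ell-3-d}$. Hence the least degree from which mean square convergence holds lies between $2(\ell-1)$ and $5(\ell-1)$. We do not determine the exact constant, and the conjecture that all correlations are Poissonian for a fixed $d$ remains open.

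Theorem 1 is deduced from a diophantine estimate.

\begin{theorem}
Let $\ell\ge2$ and let $P\in\Z[x]$ have degree $d\ge d_0(\ell)$. Let $\mathcal N(N)$ be the number of integer solutions of
\begin{equation}\label{eq}
\sum_{i=1}^\ell a_iP(x_i)=\sum_{i=1}^\ell b_iP(y_i),\qquad \sum_{i=1}^\ell a_i=\sum_{i=1}^\ell b_i=0,
\end{equation}
with $0<\sum_i(|a_i|+|b_i|)\le N$, $1\le x_i,y_i\le N$, the $x_i$ distinct and the $y_i$ distinct. Then
\[
\mathcal N(N)\ll_{P,\ell} N^{2\ell-\delta_0}
\]
for some $\delta_0=\delta_0(\ell)\in(0,1)$.
\end{theorem}

In \cite{LRT}, the coefficients in \eqref{eq} are fixed and the points on the resulting hypersurface are counted. We fix the $x_i,y_i$ instead and study the lattice of admissible coefficients, as is done for random equations in \cite{BD}. The variables are revealed one at a time, in an order depending on this lattice. A one-variable estimate (Lemma 1) shows that each new short relation among the values of $P$ is unlikely. The rest of the proof checks that these savings outweigh the number of lattice points created.

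\section{Preliminaries}

Throughout, $N$ is large and $\ve>0$ is arbitrarily small. We write $[k]=\{1,\dots,k\}$, and $\|\cdot\|$ is the Euclidean norm.

\begin{lemma}
Let $\phi\in\Z[x]$ have degree $d\ge1$ and let $\lambda,\mu$ be integral linear forms in $s$ variables. Suppose that all coefficients of $\phi,\lambda,\mu$ are at most $N^K$ in absolute value. Let $L_1,\dots,L_s\ge1$ and $H=L_1\cdots L_s$. Let $X$ be the set of $x\in[N]$ for which there is $u\in\Z^s$ with
\begin{equation}\label{rel}
|u_i|\le L_i\quad(1\le i\le s),\qquad \lambda(u)\ne0,\qquad \lambda(u)\phi(x)=\mu(u).
\end{equation}
Then $|X|\ll_{d,s,K,\ve}N^\ve H^{1/d}$.
\end{lemma}

It is important for us that the exponent does not depend on $s$. The proof is a form of Heath-Brown's $p$-adic version \cite{HB} of the determinant method of \cite{BP}. The device of comparing moduli that differ by one small prime is due to Salberger \cite{Sa}. The filtration and the count of exponents are of the kind used in \cite{CZ} and \cite{EF}.

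\begin{proof}
We may assume that $H\le N^d$ and that $1/\ve$ is an integer, $1/\ve\ge11$. For each $x\in X$ fix one $u=u(x)$ satisfying \eqref{rel}. For $b\ge0$, let $\cM_b$ be the set of monomials
\[
x^au_1^{e_1}\cdots u_s^{e_s},\qquad 0\le a<d,\quad e_1+\dots+e_s=b .
\]
They define integer valued functions on $X$. For $Y\subset X$, let $\Lambda_b(Y)\subset\Z^Y$ be the group generated by their restrictions to $Y$, and let $r_b(Y)$ be its rank. Put $B=s/\ve$ and $M=|\cM_B|$.

Call $x_0\in Y$ \emph{isolated} in $Y$ if some nonzero element of $\Lambda_B(Y)$ vanishes on $Y\setminus\{x_0\}$. Every $Y$ has at most $r_B(Y)\le M$ isolated points. We will show that each $x_0\in X$ is likely to be isolated in its residue class to a random modulus of size about $H^{1/d}$.

\emph{Step 1: a filtration.} Fix $x_0\in Y\subset X$. With $c$ the leading coefficient of $\phi$, consider the function
\[
\Theta=c^d\lambda(u)(x-x_0)^d .
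\]
For $0\le a<d$, division gives $c^dx^a(x-x_0)^d=g_1\phi+g_2$ with $g_1,g_2\in\Z[x]$ of degree less than $d$. By \eqref{rel}, $x^a\Theta=g_1(x)\mu(u)+g_2(x)\lambda(u)$ on $X$. Thus $\Theta\Lambda_b(Y)\subset\Lambda_{b+1}(Y)$, and
\[
\Lambda_B(Y)\supset\Theta\Lambda_{B-1}(Y)\supset\dots\supset\Theta^B\Lambda_0(Y).
\]
Let $r=r_B(Y)$. We have $r\ge1$, since $\lambda(u)^B\in\Lambda_B(Y)$. Starting from the smallest group in the chain, we can choose linearly independent functions
\[
f_\nu=\Theta^{j_\nu}m_\nu,\qquad m_\nu\in\cM_{B-j_\nu}\qquad(1\le\nu\le r),
\]
such that for every $j$, those with $j_\nu\ge j$ span $\Theta^j\Lambda_{B-j}(Y)\otimes\Q$. Let $\Delta(Y,x_0)$ be the least index in $\Lambda_B(Y)$ of a subgroup generated by such a system. It divides every $r\times r$ minor of the corresponding matrix $(f_\nu(x))$, so
\begin{equation}\label{Dsize}
1\le\Delta(Y,x_0)\le N^{O(1)}.
\end{equation}
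Also,
\begin{equation}\label{Dinv}
\Delta(Y',x_0)=\Delta(Y,x_0)\quad\text{if } x_0\in Y'\subset Y\text{ and } r_B(Y')=r_B(Y).
\end{equation}
Indeed, restriction $\Lambda_B(Y)\to\Lambda_B(Y')$ is then an isomorphism, and it respects the functions $\Theta^jm$.

\emph{Step 2: the determinant.} Suppose that $x_0$ is not isolated in $Y$, that $Y\subset x_0+q\Z$, and that $q$ is coprime to $\Delta=\Delta(Y,x_0)$. We claim that
\begin{equation}\label{qbound}
q\le (MN)^\ve H^{1/d}.
\end{equation}

Multiplication by $\Theta^j$ is injective on $\Lambda_{B-j}(Y)$. For if $\Theta^jg=0$ with $g\in\Lambda_{B-j}(Y)$, then $\lambda(u)^jg\in\Lambda_B(Y)$ vanishes off $x_0$. It therefore vanishes on all of $Y$, and so does $g$. It follows that
\[
\sum_\nu j_\nu=\Sigma,\qquad\text{where }\ \Sigma=\sum_{j=1}^Br_{B-j}(Y).
\]
Choose $r$ monomials in $\cM_B$ and $r$ points of $Y$ whose matrix of values has determinant $D\ne0$. Let $D_0$ be the determinant formed at the same points with a basis of $\Lambda_B(Y)$, so that $D_0\mid D$. The determinant formed with a system $(f_\nu)$ of index $\Delta$ is $\pm\Delta D_0$. It is divisible by $q^{d\Sigma}$, because $q^d\mid\Theta$ on $Y$. Hence $q^{d\Sigma}\mid D$.

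Let $E_i$ be the sum of the exponents of $u_i$ in the $r$ chosen monomials. Those divisible by $u_i^j$ remain linearly independent on $Y$ after this factor is removed, so there are at most $r_{B-j}(Y)$ of them. Summing over $j$ gives $E_i\le\Sigma$. Summing over $i$ then gives $Br\le s\Sigma$, that is, $r\le\ve\Sigma$. Therefore
\[
q^{d\Sigma}\le|D|\le r!\,N^{dr}\prod_iL_i^{E_i}\le (MN)^{\ve d\Sigma}H^{\Sigma},
\]
which is \eqref{qbound}.

\emph{Step 3: a random modulus.} Put $T=M/\ve^2$ and $R=N^{1/T}$. Let $j_0\ge0$ be the least integer with $R^{j_0}\ge H^{1/d}$, so that $j_0\le T$. Let $\mathcal J$ be the set of the $\ve T$ integers in $(j_0+10\ve T,\,j_0+11\ve T]$. They are all at most $2T$. Choose primes $p_1,p_2,\dots$ independently and uniformly from $(R,2R]$, and let $Q_j$ be the least common multiple of $p_1,\dots,p_j$.

Fix $x_0\in X$ and put $Y_j=X\cap(x_0+Q_j\Z)$. The sequence $r_B(Y_j)$ is nonincreasing and drops at most $M$ times. So there is $j\in\mathcal J$, depending on $x_0$, with
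\[
\mathbb P\big(r_B(Y_j)<r_B(Y_{j-1})\big)\le\frac M{\ve T}=\ve .
\]
Call an index $i\le j$ \emph{bad} if $p_i\mid\Delta(Y_j,x_0)$, or if $p_i=p_{i'}$ for another $i'\le j$. The integer $Q_{j-1}\Delta(Y_{j-1},x_0)$ does not depend on $p_j$. By \eqref{Dsize} it has $O(1)$ prime factors exceeding $R$, so $p_j$ divides it with probability $o(1)$. In view of \eqref{Dinv}, the index $j$ is bad with probability at most $2\ve$.

The set $Y_j$ is a symmetric function of $p_1,\dots,p_j$, so the same bound holds for every $i\le j$. With probability at least $\frac12$, there are thus at most $4\ve j\le8\ve T$ bad indices. In that event the product $q$ of the remaining primes divides $Q_j$, is coprime to $\Delta(Y_j,x_0)$, and satisfies
\[
q>R^{j_0+2\ve T}\ge N^{2\ve}H^{1/d}.
\]
This violates \eqref{qbound}, so $x_0$ is isolated in $Y_j$.

For each $j$ and each choice of primes, at most $MQ_j$ points of $X$ are isolated in their own class modulo $Q_j$. Summing the probabilities over $x_0$, we obtain
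\[
\tfrac12|X|\le\sum_{j\in\mathcal J}M(2R)^j\ll N^{12\ve}H^{1/d}.\qedhere
\]
\end{proof}

Next we set up the lattices. We use Minkowski's theorems freely, together with the existence of a reduced basis (see \cite{C}). This is a basis $g_1,\dots,g_s$ whose lengths are comparable to the successive minima, and for which $|u_j|\,\|g_j\|\ll_s\|\sum_iu_ig_i\|$ for all $u$ and $j$.

For a sublattice $W\subset\Z^k$ of any rank, let $\det W\ge1$ be its covolume in its real span $\R W$, with $\det\{0\}=1$. Define $h(W)$ and $\psi(W)$ by
\[
\det W=N^{h(W)},\qquad \psi(W)=\rk W-h(W).
\]
If the $i$-th coordinate does not vanish identically on $W$, then $W'=\{c\in W:c_i=0\}$ satisfies
\begin{equation}\label{section}
\rk W'=\rk W-1,\qquad h(W')\le h(W).
\end{equation}
Indeed, $W=W'+\Z c$ for some $c$, and $\dist(c,\R W')\ge|c_i|\ge1$.

Call $W$ primitive if $W=\R W\cap\Z^k$. For primitive $W,W'$, put $W\vee W'=(\R W+\R W')\cap\Z^k$. One has $\det(W\cap W')\det(W\vee W')\le\det W\det W'$ (see \cite{G} or \cite[Lemma 5.6]{EMM}), that is,
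\begin{equation}\label{submod}
\psi(W\cap W')+\psi(W\vee W')\ge\psi(W)+\psi(W').
\end{equation}

Given $w\in\Z^k$ and $I\subset[k]$, let
\[
\cK_I=\{c\in\Z^k:\ c\cdot w=0,\ \ c_i=0\text{ for }i\notin I\}.
\]
The sublattices of $\cK_I$ maximizing $\psi$ are primitive, and by \eqref{submod} there is a largest one. We denote it by $W_I$. It depends only on $(w_i)_{i\in I}$ and $N$. It is a member of the canonical filtration of Stuhler and Grayson \cite{G}, and $N^{\psi(W_I)}$ is the height function of \cite{EMM} for the lattice $N^{-1}\cK_I$. We need three properties:
\begin{gather}
W_I\subset W_{I'}\quad\text{if } I\subset I',\label{mono}\\
c\in W_I\quad\text{if } c\in\cK_I\text{ and }\dist(c,\R W_I)\le N,\label{absorb}\\
F(w):=\big|\{c\in\cK_{[k]}:\|c\|\le N\}\big|\ll_k N^{\psi(W_{[k]})}.\label{count}
\end{gather}
For \eqref{mono}, note that $\psi(W_I\cap W_{I'})\le\psi(W_I)$, so $\psi(W_I\vee W_{I'})\ge\psi(W_{I'})$ by \eqref{submod}. If \eqref{absorb} failed, $W_I+\Z c$ would be a larger maximizer. For \eqref{count}, let $\lambda_1,\dots,\lambda_j$ be the successive minima of $\cK_{[k]}$ not exceeding $N$. A reduced basis gives $F(w)\ll N^j/(\lambda_1\cdots\lambda_j)$. This is at most $N^{\psi(W)}$, where $W$ is generated by independent vectors realizing these minima.

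Finally, we recall the theorem of Bombieri and Pila \cite{BP}. An absolutely irreducible plane curve of degree $D\ge2$ has $O_{D,\ve}(N^{1/D+\ve})$ points in $[N]^2$, uniformly in its coefficients.

\section{Proof of Theorem 1}

We assume Theorem 2. The reduction to \eqref{eq} is the usual one \cite{RS}, \cite{LRT}. Write $e(t)=e^{2\pi it}$. By Poisson summation,
\[
R_\ell(f,N)=N^{-\ell}\sum_{a\in\Z^{\ell-1}}\widehat f\Big(\frac aN\Big)\sum_{\substack{n_1,\dots,n_\ell\le N\\ \text{distinct}}}e\Big(\sum_{i=1}^\ell a_i\theta_{n_i}\Big),
\]
where $a_\ell=-a_1-\dots-a_{\ell-1}$. The term $a=0$ equals $\int f+O(1/N)$. The terms with $\|a\|>N^{1+\ve}$ contribute $O(1/N)$, by the decay of $\widehat f$.

Take the squared modulus of the remaining sum and integrate over $\alpha\in[0,1]$. Only solutions of \eqref{eq} survive, with the $x_i$ and $y_i$ among $q_1,\dots,q_N$. The $\beta_n$ contribute factors of modulus one. Hence, for a suitable constant $C$, the left side of \eqref{var} is
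\[
\ll N^{-2}+N^{-2\ell}\mathcal N(CN^{1+\ve})\ll N^{-\delta_0+2\ell\ve}.
\]
This gives \eqref{var} with $\delta=\delta_0/2$.

The exceptional set is handled by a covering argument (compare \cite{ALL}). By periodicity we may take $\alpha\in[0,1]$. Let $E_N$ be the set where $|R_\ell(f,N)-\int f|>N^{-\delta/4}$. From \eqref{R} we have $\partial_\alpha R_\ell(f,N)\ll N^{D-1}$ with $D=\ell+d+2$. Divide $[0,1]$ into intervals of length $N^{-D}$. On each interval meeting $E_N$ we have $|R_\ell(f,N)-\int f|>\frac12N^{-\delta/4}$. By \eqref{var}, there are $O(N^{D-\delta/2})$ such intervals.

Let $N_j=\lfloor\exp\sqrt j\rfloor$. Every negative power of $N_j$ is summable, so $\limsup_jE_{N_j}$ has dimension at most $1-\delta/(2D)$. The same bound holds for the union of these sets over countably many $f$. Choose these $f$ so that they approximate the indicator function of each rational box from above and from below.

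Write $R_\ell(f,N)=\int f\,d\mu_N$, with $\mu_N$ a positive measure. For $\alpha$ outside the union just described, $\mu_{N_j}(\mathcal B)\to\operatorname{vol}\mathcal B$ for every box $\mathcal B$. If $N_j\le N\le N_{j+1}$, then \eqref{R} shows that
\[
N_j\,\mu_{N_j}\Big(\frac{N_j}N\mathcal B\Big)\le N\mu_N(\mathcal B)\le N_{j+1}\,\mu_{N_{j+1}}\Big(\frac{N_{j+1}}N\mathcal B\Big).
\]
Since $N_{j+1}/N_j\to1$, comparison with slightly smaller and larger fixed boxes gives $\mu_N(\mathcal B)\to\operatorname{vol}\mathcal B$. Thus $R_\ell(f,N)\to\int f$ for every $f$.\qed

\section{Proof of Theorem 2}

Implied constants may now depend on $P,\ell,\ve$. Let $1\le k\le2\ell-2$. Let each of $\phi_1,\dots,\phi_k$ have the form $\pm(P(x)-P(t))$ for some $t\in[N]$. For $z\in[N]^k$ put $w=(\phi_1(z_1),\dots,\phi_k(z_k))$, and use the notation of Section 2. The main estimate is
\begin{equation}\label{main}
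\sum_{z\in[N]^k}F(w)\,(\det W_{[k]})^{0.03}\ll N^{k+\ve}.
\end{equation}

For $i\notin I$, define
\begin{equation}\label{xi}
\xi(I,i)=\min_{W,\,c}\ \det W\cdot\dist(c,\R W)^{|I|+1-\rk W}.
\end{equation}
Here $W$ is either $\{0\}$ or $W_I$, and $c$ runs over the vectors of $\cK_{I\cup\{i\}}$ with $c_i\ne0$. If there is no such $c$, put $\xi(I,i)=\infty$. Note that $\xi(I,i)\ge1$, and that it depends only on the $z_j$ with $j\in I\cup\{i\}$. Set
\[
G(I,i)=\max\big(1,\ N\xi(I,i)^{-1/d}\big).
\]
The \emph{weight} of an ordering $(i_1,\dots,i_p)$ of a subset of $[k]$ is
\[
\prod_{t=1}^pG(\{i_1,\dots,i_{t-1}\},i_t).
\]

\begin{lemma}
For each fixed ordering of $[k]$, the sum of its weight over $z\in[N]^k$ is $O(N^{k+\ve})$.
\end{lemma}

\begin{proof}
Fix $(z_j)_{j\in I}$, and hence $W_I$. We claim that, for $1\le V\le N^d$,
\begin{equation}\label{level}
\big|\{z_i\in[N]:\xi(I,i)\le V\}\big|\ll N^\ve V^{1/d}.
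\end{equation}
Consider one of the two choices of $W$ in \eqref{xi}. Put $s=|I|+1-\rk W$ and $\rho=(V/\det W)^{1/s}$. We may assume $\rho\ge1$, because $\dist(c,\R W)\ge|c_i|\ge1$.

Let $\Gamma$ be the projection of $\Z^{I\cup\{i\}}$ orthogonal to $W$. It has rank $s$ and covolume $1/\det W$. It is generated by vectors of length at most $1$, so a reduced basis $g_1,\dots,g_s$ has $\|g_j\|\ll1$. If $\dist(c,\R W)\le\rho$, the projection of $c$ is $\sum u_jg_j$ with
\[
|u_j|\le L_j:=C\rho/\|g_j\| .
\]
For a suitable constant $C$ we have $L_j\ge1$ and $\prod L_j\ll\rho^s\det W=V$.

The forms $c\mapsto c_i$ and $c\mapsto-\sum_{j\in I}c_jw_j$ vanish on $W$. They therefore define integral linear forms $\lambda(u)$ and $\mu(u)$, independent of $z_i$. Their coefficients are their values at the $g_j$, which are $O(N^d)$. The conditions on $c$ become $\lambda(u)\ne0$ and $\lambda(u)\phi_i(z_i)=\mu(u)$. Lemma 1 now gives \eqref{level}.

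By \eqref{level} and a dyadic decomposition, $\sum_{z_i\le N}G(I,i)\ll N^{1+\ve}$. The lemma follows on summing over the variables in reverse order.
\end{proof}

\begin{lemma}
Let $z\in[N]^k$, $m=\rk W_{[k]}$ and $h=h(W_{[k]})$. Then some ordering of $[k]$ has weight $\gg N^{m-0.97h}$.
\end{lemma}

\begin{proof}
We begin with a simple bound. Suppose that $\cK_I$ contains a lattice $U$ of rank $p$ with $h(U)\le h$. Then $I$ has an ordering of weight $\gg N^S$, where
\begin{equation}\label{harm}
S=\sum_{t=1}^p\max\Big(0,\ 1-\frac{(|I|-p+t)h}{td}\Big).
\end{equation}
This is trivial for $p=0$. For $p\ge1$, Minkowski's theorem gives a nonzero $c\in U$ with $\|c\|\ll N^{h/p}$. Place last an index $i$ with $c_i\ne0$. Taking $W=\{0\}$ in \eqref{xi}, we get $\xi(I\setminus\{i\},i)\ll N^{|I|h/p}$. This accounts for the term $t=p$. By \eqref{section}, the other terms follow by induction applied to $I\setminus\{i\}$.

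With $I=[k]$ and $U=W_{[k]}$, we obtain
\[
S\ge m-\frac hd\Big(m+(k-m)\sum_{t=1}^m\frac1t\Big).
\]
The bracket increases with $k$. For $k=2,4,6,8$, its maximum over $m\le k$ is $2,\ 5,\ \frac{17}2,\ \frac{37}3$ respectively. Each of these is less than $0.97\,d_0(\ell)$ for the corresponding $\ell=2,3,4,5$. This proves the lemma for $\ell\le5$.

From now on $\ell\ge6$, so that $k/d\le\frac25$. Used alone, \eqref{harm} would lose a factor $\log k$. We avoid this by taking $W=W_I$ in \eqref{xi} for the last indices.

Put $I_k=[k]$. As long as $W_{I_t}\ne\{0\}$, choose an index $i_t\in I_t$ whose coordinate does not vanish identically on $W_{I_t}$, and put $I_{t-1}=I_t\setminus\{i_t\}$. The process stops at some $k_0\ge0$ with $W_{I_{k_0}}=\{0\}$. Write $W_t=W_{I_t}$, $m_t=\rk W_t$ and $h_t=h(W_t)$. By \eqref{mono}, $W_{t-1}$ is a proper primitive sublattice of $W_t$ for $k_0<t\le k$. Define $r_t\ge1$ and $b_t$ by
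\[
m_t-m_{t-1}=r_t,\qquad h_t-h_{t-1}=r_tb_t .
\]
By maximality and \eqref{section}, $0\le\psi(W_t)-\psi(W_{t-1})\le1$. This says that
\begin{equation}\label{bt}
1-\frac1{r_t}\le b_t\le1 .
\end{equation}
In particular, $h_t$ is nondecreasing in $t$.

We claim that there is $c\in W_t$ with
\begin{equation}\label{newvec}
c_{i_t}\ne0,\qquad\dist(c,\R W_{t-1})\ll N^{b_t}.
\end{equation}
The projection of $W_t$ orthogonal to $W_{t-1}$ has rank $r_t$ and covolume $N^{r_tb_t}$. Choose $c^{(1)},\dots,c^{(r_t)}\in W_t$ whose projections are independent and realize its successive minima. If $c^{(1)}_{i_t}\ne0$, take $c=c^{(1)}$. Otherwise $c^{(1)}\in\cK_{I_{t-1}}\setminus W_{t-1}$, so by \eqref{absorb} the first minimum exceeds $N\ge N^{b_t}$. Minkowski's second theorem then shows that all the minima are $\ll N^{b_t}$. The $c^{(j)}$ and $W_{t-1}$ span $\R W_t$, so some $c^{(j)}$ has nonzero $i_t$-coordinate. This proves \eqref{newvec}.

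Since $m_{t-1}\ge t-1-k_0$ and $h_{t-1}+b_t\le h_t\le h$, we deduce that
\begin{equation}\label{xit}
\xi(I_{t-1},i_t)\ll N^{h_{t-1}+(t-m_{t-1})b_t}\le N^{h+k_0b_t}.
\end{equation}
Put
\[
J=k-k_0,\qquad m'=m-J=\sum_t(r_t-1),\qquad v=\frac{k_0}d\le\frac25 .
\]
By \eqref{bt}, we have $r_tb_t\ge r_t-1$, and $b_t\ge\frac12$ whenever $r_t\ge2$. As $\sum r_tb_t=h$, it follows that
\[
m'\le h,\qquad\sum_tb_t=h-\sum_t(r_t-1)b_t\le h-\frac{m'}2 .
\]
Place $i_{k_0+1},\dots,i_k$ last, in this order. By \eqref{xit}, they contribute to the weight a factor $\gg N^{S_1}$, where
\begin{equation}\label{S1}
S_1=J-\frac{Jh+k_0(h-m'/2)}d=J-\frac{kh}d+\frac{vm'}2 .
\end{equation}
If $m'=0$, then $S_1\ge m-\frac25h$ and we are done.

Suppose that $m'\ge1$. By \eqref{section}, the lattice $U=W_{[k]}\cap\cK_{I_{k_0}}$ has rank at least $m'$ and $h(U)\le h$. In particular $v>0$. By \eqref{harm}, $I_{k_0}$ has an ordering of weight $\gg N^{S_2}$, where
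\[
S_2=m'-\sum_{t=1}^{m'}\min\Big(1,\frac{vh}t\Big).
\]
The function $\min(1,vh/t)$ is nonincreasing, and it is at least $v$ on $[m',h]$. Therefore
\[
\sum_{t=1}^{m'}\min\Big(1,\frac{vh}t\Big)\le\int_0^h\min\Big(1,\frac{vh}t\Big)dt-v(h-m')=vh\log\frac1v+vm'.
\]
Combining this with \eqref{S1} and $m'\le h$, we find
\[
S_1+S_2\ge m-h\Big(\frac25+\frac v2+v\log\frac1v\Big).
\]
The bracket is increasing for $0<v\le\frac25$. At $v=\frac25$ it equals $\frac35+\frac25\log\frac52<0.97$.
\end{proof}

By \eqref{count}, the summand in \eqref{main} is $\ll N^{m-0.97h}$. By Lemma 3, it is bounded by a constant times the sum of the weights of the $k!$ orderings. Thus \eqref{main} follows from Lemma 2.

We now count the solutions of \eqref{eq}.

Suppose first that $(x_i)$ and $(y_i)$ have exactly $g\ge1$ entries in common, and fix the pattern of coincidences. Let $z_1,\dots,z_{k+1}$ be the distinct entries, where $k=2\ell-g-1\le2\ell-2$. Collecting terms in \eqref{eq} gives $\sum c_jP(z_j)=0$ with $\sum c_j=0$ and $\|c\|\le N$. Equivalently,
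\[
\sum_{j=1}^kc_j\big(P(z_j)-P(z_{k+1})\big)=0 .
\]
Apply \eqref{main} for each value of $z_{k+1}$. This shows that there are $O(N^{k+1+\ve})$ pairs $(z,c)$, including those with $c=0$. Given $c$, the vectors $a,b$ are determined by the $g$ coordinates of $a$ at the common entries. The sum of these coordinates is prescribed, so there are $O(N^{g-1})$ choices. These solutions therefore contribute
\begin{equation}\label{c1}
O(N^{2\ell-1+\ve}).
\end{equation}

Now suppose that all $2\ell$ entries are distinct. Let $k=2\ell-2$ and
\[
w=\Big(\big(P(x_i)-P(x_\ell)\big)_{i<\ell},\ \big(P(y_\ell)-P(y_i)\big)_{i<\ell}\Big).
\]
The vector $(a_1,\dots,a_{\ell-1},b_1,\dots,b_{\ell-1})$ determines $a,b$. It is a nonzero element of $\cK_{[k]}$ of norm at most $N$. By \eqref{absorb}, the lattice $W=W_{[k]}$ has rank $m\ge1$. Put $\eta=1/(4k^2)$. Applying \eqref{main} for each $x_\ell,y_\ell$, we see that the solutions with $\det W>N^\eta$ contribute
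\begin{equation}\label{c2}
O(N^{2\ell-0.03\eta+\ve}).
\end{equation}

A sublattice of $\Z^k$ with $\det W\le N^\eta$ has a basis of vectors of length $O(N^\eta)$. So there are $O(N^{k^2\eta})=O(N^{1/4})$ such lattices. Fix one of them, of rank $m\ge1$. It contains $O(N^m)$ vectors of norm at most $N$. We claim that the number of $(x,y)$ with distinct entries for which $w$ is orthogonal to $W$ is
\begin{equation}\label{fixedW}
O(N^{2\ell-m-1/2+\ve}).
\end{equation}

Rename the variables $z_1,\dots,z_{2\ell}$. Orthogonality to $W$ amounts to $m$ independent linear equations in $P(z_1),\dots,P(z_{2\ell})$, each with coefficients summing to zero. Put the system in reduced echelon form. After relabelling, its first equation is
\begin{equation}\label{one}
c_1P(z_1)+\dots+c_pP(z_p)=0,\qquad c_1\cdots c_p\ne0,\quad c_1+\dots+c_p=0 .
\end{equation}
Here $p\ge2$, and the equation involves one pivot variable and $p-1$ of the $2\ell-m$ free variables. The other pivot variables have $O(1)$ values once the free variables are given. For \eqref{fixedW}, it is thus enough to show that \eqref{one} has $O(N^{p-3/2+\ve})$ solutions in distinct $z_j\in[N]$, uniformly in the $c_j$.

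If $p=2$, the equation is $P(z_1)=P(z_2)$. It has $O(1)$ solutions in distinct positive integers.

If $p\ge3$, fix $z_3,\dots,z_p$ and consider the curve $c_1P(z_1)+c_2P(z_2)=c_0$, where $c_0=-\sum_{j\ge3}c_jP(z_j)$. If it contains no line over $\mathbb C$, the Bombieri--Pila theorem applied to its components gives $O(N^{1/2+\ve})$ points, as required. If it contains a line, then
\[
c_1P(z)+c_2P(\gamma z+\gamma')=c_0
\]
identically in $z$, for some $\gamma\ne0$ and $\gamma'$. The coefficients of $z^d$ and $z^{d-1}$ leave at most $d$ possibilities for $(\gamma,\gamma')$, and hence for $c_0$. So this happens for $O(N^{p-3})$ choices of $z_3,\dots,z_p$. Each gives $O(N)$ points, for a total of $O(N^{p-2})$.

This establishes \eqref{fixedW}. The solutions with $\det W\le N^\eta$ therefore contribute $O(N^{2\ell-1/4+\ve})$. Together with \eqref{c1} and \eqref{c2}, this gives Theorem 2 with $\delta_0=\eta/50$.\qed

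\end{document}
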